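\documentclass[11pt, a4paper, oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb, mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\boE}{\mathcal{E}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boP}{\mathcal{P}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\st}{\::\:}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

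\title[Exponentially mixing surface diffeomorphisms]{Multiple mixing and Pesin sets for exponentially mixing surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A diffeomorphism is exponentially mixing if the correlations of two Lipschitz
observables decay exponentially fast. Dolgopyat, Kanigowski and Rodriguez
Hertz asked whether the same is then true for any number of observables. We
show that it is for $C^\infty$ area preserving diffeomorphisms of closed
surfaces, with no further assumption. We also show that such a diffeomorphism
has exponential large deviations for its Lyapunov exponent, exponential
returns to Pesin sets, and a Young tower with exponential tails.
\end{abstract}

\maketitle

\section{Introduction and main results}

Exponential decay of correlations usually comes at the end of the study of a
chaotic system. One first builds a geometric structure, such as a Markov
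partition or a Young tower, in which hyperbolicity is controlled outside of
exponentially small sets. The decay follows, together with many other
statistical properties. One may wonder whether this structure carries more
information than the decay itself.

Dolgopyat, Kanigowski and Rodriguez Hertz proved in~\cite{DKR} that a
$C^{1+\alpha}$ diffeomorphism which is exponentially mixing for a smooth
measure is Bernoulli, and therefore mixing of all orders. Their proof gives no
rate, as it goes through Oseledets theorem, whose speed of convergence is not
known a priori. They asked whether exponential mixing implies exponential
mixing of all orders~\cite[Question~1.5]{DKR}. We answer this question for
$C^\infty$ area preserving diffeomorphisms of surfaces, by showing that
exponential mixing makes Oseledets theorem quantitative in this setting.

\bigskip

In the whole article, $M$ is a closed connected surface, $m$ is a probability
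measure with a smooth positive density, which we call the area, and $f$ is a
$C^\infty$ diffeomorphism of $M$ preserving $m$. We write
$\norm{\phi}_{\Lip}=\sup\abs{\phi}+\Lip(\phi)$. A sequence of sets indexed by
$n$ is \emph{exponentially small} if their measures are at most $Ce^{-n/C}$
for some $C>0$.

\begin{definition}
Let $k\geq 2$. The map $f$ is exponentially mixing of order $k$ if there
exists $C>0$ such that, for all Lipschitz functions $\phi_1,\dotsc,\phi_k$ and
all integers $n_1<\dotsb<n_k$,
\begin{equation*}
  \abs*{\int \prod_{i=1}^k \phi_i\circ f^{n_i} \dd m-\prod_{i=1}^k\int\phi_i \dd m}
  \leq Ce^{-\min_i (n_{i+1}-n_i)/C}\prod_{i=1}^k \norm{\phi_i}_{\Lip}.
\end{equation*}
For $k=2$, we simply say that $f$ is exponentially mixing.
\end{definition}

By smoothing, one gets the same notion with H\"older or $C^r$ observables.

\subsection{Mixing of all orders}

\begin{thm}
\label{thm:orders} If $f$ is exponentially mixing, then it is exponentially
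mixing of order $k$ for every $k\geq 2$.
\end{thm}

The closest earlier result is due to Maldonado and O'Hare~\cite{MO}. They
obtain this conclusion for SRB measures of $C^{1+\alpha}$ diffeomorphisms in
any dimension, under the additional hypothesis that Pesin sets have
exponential tails. In our setting, that hypothesis is a consequence of
exponential mixing, see Theorem~\ref{thm:pesin}~(1). Some assumption on the
measure is needed: Bassols Cornudella and Castro have given counterexamples
with singular measures, even for linear Anosov maps of the torus (see the
introduction of~\cite{MO}). Our proof uses both the dimension and the infinite
smoothness, and we make no claim in higher dimension or lower regularity.

\subsection{Large deviations and Pesin sets}

Assume that $f$ is exponentially mixing. Its Lyapunov exponents are
$\pm\lambda$ with $\lambda>0$, by~\cite{DKR} or Lemma~\ref{lem:osc} below.
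Denote by $E^u$ and $E^s$ the Oseledets directions.

\begin{thm}
\label{thm:LD} If $f$ is exponentially mixing, then for any $\epsilon>0$ and
any continuous function $\phi$, the sets
\begin{equation*}
  \{x \st \abs{\log\norm{Df^n(x)}-n\lambda}\geq \epsilon n\}
  \quad\text{and}\quad
  \Bigl\{x \st \abs[\Big]{\sum_{j=0}^{n-1}\phi(f^jx)-n\int\phi \dd m}\geq \epsilon n\Bigr\}
\end{equation*}
are exponentially small.
\end{thm}

Let $e^u$ and $e^s$ be unit vectors in $E^u(x)$ and $E^s(x)$, and let
$\omega(x)$ be the sine of their angle. For $\epsilon>0$, set
\begin{equation*}
  R_\epsilon(x)=\sup_{j,k\in\Z} e^{-\epsilon(\abs{j}+\abs{k})/2}
  \max\left(\frac{\abs{Df^je^u}}{\abs{Df^ke^u}}e^{-\lambda(j-k)},
  \frac{\abs{Df^je^s}}{\abs{Df^ke^s}}e^{\lambda(j-k)},
  \frac{1}{\omega(f^jx)}\right).
\end{equation*}
This function is finite almost everywhere, and changes by a factor at most
$e^\epsilon$ under $f$. The sets $\{R_\epsilon\leq C\}$ are the \emph{Pesin
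sets}.

\begin{thm}
\label{thm:pesin} Assume that $f$ is exponentially mixing. For any
$\epsilon,\delta>0$, there exists $C>0$ such that
\begin{enumerate}
\item $m\{R_\epsilon>e^n\}\leq Ce^{-n/C}$ for all $n$;
\item $m\{x \st \Card\{0\leq j<n \st R_\epsilon(f^jx)>C\}\geq\delta n\}\leq
    Ce^{-n/C}$ for all $n$.
\end{enumerate}
\end{thm}

Estimates such as (2) were deduced from large deviations by Gou\"ezel and
Stoyanov~\cite{GS}, for cocycles over uniformly hyperbolic maps, and we follow
their argument for this last deduction. For smooth surface diffeomorphisms,
strong recurrence to Pesin sets is known for measures of maximal
entropy~\cite{BCS} and for potentials with small oscillation~\cite{LY}. These
results do not cover the area in general.

\subsection{Application to Young towers}

Young proved in~\cite{young} that a mixing SRB measure which comes from a
tower with exponential tails is exponentially mixing. Together with the towers
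of Climenhaga, Luzzatto and Pesin~\cite{CLP}, our results give the converse.

\begin{cor}
\label{cor:young} The map $f$ is exponentially mixing if and only if $m$ is
mixing and is the SRB measure of a Young tower with exponential tails.
\end{cor}

Earlier converses to Young's theorem, for nonuniformly expanding
maps~\cite{AFLV} and for a class of diffeomorphisms~\cite{AMM}, are mainly
concerned with polynomial and stretched exponential rates.

\subsection{Turning points}

All these results follow from an estimate on near tangencies between the
stable and unstable directions.

\begin{definition}
We denote by $H(n,h)$ the set of $x\in M$ for which there are a unit vector
$u\in T_xM$ and integers $a,b\geq 0$ with $a+b\leq n$, such that
$\abs{Df^{-a}u}\leq 2^{-h}$ and $\abs{Df^bu}\leq 2^{-h}$. Its elements are
called turning points.
\end{definition}

\begin{thm}
\label{thm:turning} If $f$ is exponentially mixing, then $H(n,\theta n)$ is
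exponentially small for every $\theta>0$.
\end{thm}

Here is the idea of the proof. If turning points are too numerous, we zoom in
on them, iterating forward and backward at the same time. In the limit, the
fluctuations of $E^s$ along some unstable manifold coincide, up to a
polynomial, with those of $E^u$ along some stable manifold. These manifolds are
seen at distant times, so exponential mixing allows us to translate one of
them while the other stays fixed. This forces the fluctuations to be
polynomial. Then $E^s$ is essentially continuous along unstable manifolds,
which leaves no room for the turning points we started from. The main
technical difficulty is that other turning points, at all smaller scales, can
spoil the zoom. It is dealt with by working at the critical value of $\theta$.

The description of an invariant direction by a function modulo polynomials,
called a template, is due to Tsujii~\cite{tsujii}, and the dichotomy between
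polynomial and non-polynomial templates is central in~\cite{TZ, EPZ}. We also
use Yomdin's subdivision method~\cite{yomdin}, in the form of Burguet's
bounded curves~\cite{burguet}, and Furstenberg's idea of
microsets~\cite{furstenberg}.

Theorem~\ref{thm:orders} is deduced from Theorem~\ref{thm:turning} in
Section~\ref{sec:orders}. Theorem~\ref{thm:turning} is proved in
Sections~\ref{sec:growth} and~\ref{sec:turning}, and the remaining statements
in Section~\ref{sec:pesin}.

\section{Preliminaries}

From now on, $f$ is exponentially mixing, with rate $C2^{-\eta n}$ for some
$\eta\in(0,1)$. All the statements below also apply to $f^{-1}$.

\subsection{The derivative in triangular form}

We choose a Riemannian metric whose area is $m$, and an isometric embedding of
$M$ in a Euclidean space. Higher derivatives of curves and distances between
tangent vectors are computed in this space, maps on $M$ being extended by the
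nearest point projection. Fix an integer $\Lambda\geq 1$ with
$\norm{Df^{\pm1}}\leq 2^\Lambda$. Let $\pi:TM\to M$ be the projection, and
$\hat m$ the Liouville probability on the unit tangent bundle $SM$. A
\emph{segment} is a geodesic $\ell:[0,1]\to M$ with unit speed. As the geodesic
flow preserves $\hat m$, this measure is an average over segments of the
images of Lebesgue measure under $\ell'$. The Lebesgue measure of
$Z\subseteq\R$ is denoted by $\abs{Z}$.

For a nonzero vector $v$, write $v_j=Df^jv$ and $D_j=D_j(v)=\abs{v_j}$. Since
$\norm{Df^j(x)}\geq 1$ everywhere,
\begin{equation}
\label{eq:direction}
  \hat m\{v \st D_j(v)<\rho\}\leq C\rho \quad\text{for all $j$ and all $\rho>0$}.
\end{equation}
Let $v_j^*$ be orthogonal to $v_j$, with norm $1/D_j$. As $f$ preserves the
area, the signs can be chosen so that $Df\,v_j^*=v_{j+1}^*+\beta_jv_{j+1}$ for
some numbers $\beta_j=\beta_j(v)$. They are determined by the choice of
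$v_0^*$, the other choice changing all their signs. Along a curve, we make
this choice continuously and transport it by $f$. Then
$\beta_j(v)=\beta_0(v_j)$, and $\beta_0$ is smooth and homogeneous of degree
$-2$. For $j\leq k$ and $\alpha\in\R$,
\begin{equation}
\label{eq:triangular}
  Df^{k-j}(v_j^*+\alpha v_j)=v_k^*+(\alpha+\beta_j+\dotsb+\beta_{k-1})v_k,
  \qquad \abs{\beta_j}\leq CD_j^{-2}.
\end{equation}
The corresponding numbers for $f^{-1}$ are $\beta_j^-=-\beta_{-j-1}$.

\subsection{Short arcs}

A vector is \emph{$(K,T)$-monotone} if $D_i\leq KD_j$ for all $0\leq i\leq
j\leq T$. In the next two lemmas, $K$ is larger than a constant depending only
on $f$ and $M$, and $T\leq K$. Moreover, $\sigma$ is a smooth curve with unit
speed and geodesic curvature at most $K$, and $D_j(z)=D_j(\sigma'(z))$.

\begin{lem}
\label{lem:arc} Assume that $\sigma'(z)$ is $(K,T)$-monotone and that
$\Delta=\abs{z'-z}D_T(z)\leq K^{-9}$. Then, for $0\leq j\leq T$, one has
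$\abs{\log(D_j(z')/D_j(z))}\leq K^8\Delta$, and the curvature of $f^j\sigma$
at $z'$ is at most $K^5$.
\end{lem}
\begin{proof}
Let $\kappa_j$ be the absolute curvature of $f^j\sigma$. The quantity
$\kappa_jD_j^3$ is the area spanned by the velocity and the covariant
acceleration, so $\kappa_{j+1}D_{j+1}^3\leq(\kappa_j+C)D_j^3$. As long as all
the ratios $D_j(z')/D_j(z)$ stay in $[1/2,2]$, this gives
$\kappa_j\leq(4K)^3(K+CT)\leq K^5$. Since $\log(D_{i+1}/D_i)$ is a smooth
function of the unit tangent vector to $f^i\sigma$, we then have
\begin{equation*}
  \abs{(\log D_j)'}\leq C\sum_{i<j}(1+\kappa_i)D_i\leq K^8D_T(z).
\end{equation*}
As $K^8\Delta\leq 1/K$, the lemma follows by continuity in $z'$.
\end{proof}

To apply mixing to a curve, one thickens it. This classical idea is also at
the basis of~\cite{DKR, MO}. On a surface, it can be implemented without
stable manifolds.

\begin{lem}
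\label{lem:thick} Assume that $\sigma$ is defined on $[0,\rho]$, with
$K^{-20}\leq\rho\leq K^{-2}$. Let $Z$ be the set of $z$ such that $\sigma'(z)$
is $(K,T)$-monotone. There is a probability density $g$ on $M$ with
$\norm{g}_{\Lip}\leq K^{150}$ such that, for all Lipschitz functions
$\phi_j:M\to[0,1]$,
\begin{equation*}
  \frac1\rho\int_Z\prod_{j=0}^T\phi_j(f^j\sigma(z)) \dd z
  \leq\int g\prod_{j=0}^T\phi_j\circ f^j \dd m+\frac CK+K^{-50}\sum_{j=0}^T\Lip(\phi_j).
\end{equation*}
\end{lem}
\begin{proof}
Let $u_0=K^{-60}$. For $z\in Z$ and $\abs{u}\leq u_0$, put $v=\sigma'(z)$ and
$\Phi(z,u)=f^{-T}(\exp(uv_T^*))$. The curvature of $f^T\sigma$ at $z$ is at
most $K^5$, and $\abs{uv_T^*}\leq Ku_0$. Since $\abs{v_T}\abs{v_T^*}=1$ and
$f$ preserves the area, the Jacobian of $\Phi$ is at least $1-1/K$.

Let $w_j=Df^{j-T}v_T^*=v_j^*-(\beta_j+\dotsb+\beta_{T-1})v_j$.
By~\eqref{eq:triangular}, $1/D_j\leq\abs{w_j}\leq K^4/D_j$. Hence $v_T^*$ is
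$(K^5,T)$-monotone for $f^{-1}$. We apply Lemma~\ref{lem:arc} to $f^{-1}$ and
to the geodesic $u\mapsto\exp(uv_T^*)$, with the constant $K^5$ and with
$\Delta=\abs{uw_0}\leq K^{-56}$. It gives
\begin{equation}
\label{eq:shadow}
  d(f^j\Phi(z,u),f^j\sigma(z))\leq 2K^5u_0 \quad (0\leq j\leq T),
\end{equation}
and $\Phi(z,u)=\sigma(z)+uw_0+O(u_0K^{-12})$. The normal component of $w_0$
has norm $1$, and its tangential component has norm at most $K^4$. Thus, the
image of $\Phi$ lies within distance $(1+1/K)u_0$ of the curve $\tilde\sigma$
obtained by extending $\sigma$ at both ends by geodesics of length $K^5u_0$.

Let us show that $\Phi$ is injective. Assume $\Phi(z,u)=\Phi(z',u')$.
By~\eqref{eq:shadow}, the points $f^j\sigma(z)$ and $f^j\sigma(z')$ are within
$4K^5u_0$ for all $j\leq T$. We claim that $\abs{z-z'}D_j(z)\leq K^6u_0$. This
holds for $j=0$, as $\sigma$ is almost straight. If it holds for $j$, then
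$\abs{z-z'}D_{j+1}(z)\leq K^{-9}$. By Lemma~\ref{lem:arc} up to time $j+1$,
the arc $f^{j+1}\sigma([z,z'])$ is almost straight, and its endpoints are at
distance at least $\abs{z-z'}D_{j+1}(z)/4$. The claim follows. For $j=T$, we
get an arc of length at most $2K^6u_0$ and curvature at most $K^5$. Its normal
geodesics of length at most $Ku_0$ are pairwise disjoint, so $(z,u)=(z',u')$.

Let $\psi:M\to[0,1]$ be $K/u_0$-Lipschitz, equal to $1$ within distance
$(1+1/K)u_0$ of $\tilde\sigma$ and to $0$ beyond $(1+2/K)u_0$. Then
$\int\psi \dd m=2u_0\rho(1+O(1/K))$. The lemma follows, with
$g=\psi/\int\psi \dd m$, from~\eqref{eq:shadow} and the change of variables
$\Phi$.
\end{proof}

The next lemma is a uniform version of the argument of~\cite{DKR} for the
positivity of $\lambda$.

\begin{lem}
\label{lem:osc} Let $\chi_0=\eta/100$. If $L$ is large enough, every nonzero
vector satisfies $\max_{0\leq i,j\leq L}D_i/D_j\geq 2^{\chi_0L}$.
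\end{lem}
\begin{proof}
Let $K=2^{\chi_0L}$, and assume that this fails for a vector at $x$.
By~\eqref{eq:triangular}, $\norm{Df^{j-i}(f^ix)}\leq K^3$ for $0\leq i,j\leq
L$. By Lemma~\ref{lem:arc} with the constant $K^3$, applied to the geodesics
through $x$, the map $f^L$ sends $B(x,K^{-30})$ into $B(f^Lx,2K^{-27})$.
Apply exponential mixing to a bump function on the first ball, and to a
function of bounded norm and integral at least $1/2$ which vanishes on the
second one. We get $K^{-60}\leq C2^{-\eta L}K^{30}=CK^{-70}$, which is false
for large $L$.
\end{proof}

\subsection{Pesin theory and templates}
\label{subsec:templates}

We need three classical facts, and their analogues for $f^{-1}$.
See~\cite[Chapters~7 and~8]{BP} and~\cite[Part~II]{KSt} for the first two,
and~\cite[Section~2]{KS} for the third one.
\begin{enumerate}
\item[(P1)] For any invariant probability, almost every point with nonzero
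    exponents belongs to a \emph{Pesin block}. This is a compact set on which
    $E^u$, $E^s$ and the local stable manifolds vary continuously, with the
    following absolute continuity property. Let $\gamma$ be a $C^2$ arc and
    $Z$ a compact set of interior parameters, with $\gamma(z)$ in the block
    and $\gamma'(z)\in E^u$ for $z\in Z$. If $\abs{Z}>0$, the local stable
    manifolds through $\gamma(Z)$ cover a set of positive area. If
    $\gamma_n\to\gamma$ in $C^2$, the stable holonomy from $\gamma(Z)$ to
    $\gamma_n$ tends uniformly to the identity, and its Jacobian to $1$.
\item[(P2)] A measurable set has full area if and only if it has full length
    in $W^u(x)$ for $m$-almost every $x$.
\item[(P3)] There is an invariant set $X$ of Oseledets regular points, with
    $m(X)=1$, and a measurable family of smooth parametrizations
    $\gamma_w:\R\to W^u(x)$, for $x\in X$ and $w\in E^u(x)\setminus\{0\}$,
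    such that
    \begin{equation*}
      \gamma_w'(0)=w,\quad f\circ\gamma_w=\gamma_{Dfw},\quad
      \gamma_{cw}(z)=\gamma_w(cz),\quad \gamma_{\gamma_w'(y)}(z)=\gamma_w(y+z)
    \end{equation*}
    whenever both sides are defined. If $\abs{w}=1$, the $C^4$ norm of
    $\gamma_w$ on $[-1/C(x),1/C(x)]$ is at most $C(x)$, where $C(f^{-j}x)$
    grows subexponentially.
\end{enumerate}
By (P3), on any compact interval, the \emph{distortion} of $f^{-j}\gamma_w$
(the ratio of its largest and smallest speeds) tends to $1$, and the third
derivative of $z\mapsto\beta_{-j}(\gamma_w'(z))$ is at most
$\abs{Df^{-j}w}e^{o(j)}$. Subtract from each of these functions its Taylor
polynomial of degree $2$ at $0$, and sum over $j\geq 1$. We obtain a
continuous function $\Upsilon_w$ on $\R$. The \emph{template} of $w$ is
\begin{equation*}
  \Theta_w(z)=\Upsilon_w(z)+\sum_{j\geq 0}\beta_j(\gamma_w'(z)),
\end{equation*}
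with the value $0$ if the series diverges. It is defined up to a global sign.
If $\gamma_w(z)\in X$, the series converges, and~\eqref{eq:triangular} shows
that
\begin{equation}
\label{eq:Es}
  E^s(\gamma_w(z))=\R\cdot\bigl(v^*-(\Theta_w(z)-\Upsilon_w(z))v\bigr),
  \qquad v=\gamma_w'(z).
\end{equation}
Up to sign and to the addition of a quadratic polynomial, we have almost
everywhere
\begin{equation}
\label{eq:covariance}
  \Theta_{Dfw}(z)=\Theta_w(z),\qquad \Theta_{cw}(z)=c^{-2}\Theta_w(cz),\qquad
  \Theta_{\gamma_w'(y)}(z)=\Theta_w(y+z).
\end{equation}
For $w\in E^s$, we define $\gamma_w$, $\Upsilon_w$ and $\Theta_w$ in the same
way, using $f^{-1}$.

Say that a Borel function on $\R$ is \emph{partly polynomial} if it coincides
with a polynomial on a set of positive measure. By Fubini, this means that for
some $r$ its divided difference of order $r$ vanishes on a subset of
$\R^{r+1}$ of positive measure. In a Borel family of functions, this is
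therefore a Borel condition.

\begin{lem}
\label{lem:dichotomy} One of the following holds.
\begin{enumerate}
\item[(R)] For almost every $x$, the templates of the vectors of $E^u(x)$ are
    not partly polynomial.
\item[(S)] There is a set $X_1\subseteq X$ of full area such that, for $x\in
    X_1$, the restriction of $E^s$ to $X_1\cap W^u(x)$ is continuous for the
    topology of the leaf.
\end{enumerate}
\end{lem}
\begin{proof}
Let $w$ be a unit vector in $E^u(x)$. Consider the set of $x$ such that $0$ is
a density point of $\{\Theta_w=P\}$ for some polynomial $P$, necessarily
unique. It is invariant by~\eqref{eq:covariance}. If (R) fails, it has
positive area by (P2), and hence full area. Let $p(x,\rho)$ be the proportion
of $[-\rho,\rho]$ on which $\Theta_w=P$. It tends to $1$ when $\rho\to0$,
uniformly on some set of positive area. Almost every backward orbit visits
this set infinitely often, and $p(x,\rho)=p(f^{-j}x,\rho\abs{Df^{-j}w})$.
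Hence $p(x,\rho)=1$ for all $\rho$, i.e., $\Theta_w=P$ almost everywhere.

Let $X_1$ be the set of $x\in X$ where this holds and moreover
$\Theta_w(0)=P(0)$. It has full length in almost every leaf, hence full area.
If $x$ and $\gamma_w(z)$ are in $X_1$, then $\Theta_w(z)=P(z)$. Thus, (S)
follows from~\eqref{eq:Es}.
\end{proof}

\section{Multiple mixing from the estimate on turning points}
\label{sec:orders}

In this section, we assume Theorem~\ref{thm:turning} and we prove
Theorem~\ref{thm:orders}, by induction on $k\geq 3$. Assume that all the
orders less than $k$ hold with a rate $C2^{-cn}$, where $c\leq 1$. Let
$0=n_1<\dotsb<n_k$, and let $n$ be the smallest of the gaps $n_{i+1}-n_i$.

Let $Q=(\Lambda k^2+1)/c$, and sort the gaps by size. Suppose that some gap
$h$ is followed in this list by a gap larger than $Qh$. Group together the
times that are linked by gaps at most $h$. Each group defines one observable,
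and the product of their norms is at most $2^{\Lambda
k^2h}\prod\norm{\phi_i}_{\Lip}$. The result follows from the induction
assumption, applied first to the groups and then inside each group. Hence, we
may assume that $n_k\leq kQ^kn$.

We may also assume that $0\leq\phi_i\leq 1$ and $\Lip(\phi_i)\leq 1$. It is
enough to bound the correlation from above. Indeed, the $2^k$ correlations
obtained by replacing some of the $\phi_i$ by $1-\phi_i$ add up to zero.

Let $K=2^{cn/1000}$, and let $V$ be the set of $(K,n_k)$-monotone unit
vectors. If $v\notin V$, then $D_i>KD_j$ for some $i<j\leq n_k$. Either
$D_j<K^{-1/2}$, or $D_i>K^{1/2}$. In the second case, $f^i\pi v\in
H(n_k,cn/2000)$. By~\eqref{eq:direction} and Theorem~\ref{thm:turning}, the
complement of $V$ is exponentially small.

Fix a segment $\ell$, and let $Y=\{y \st \ell'(y)\in V\}$. Consider the
maximal dyadic intervals $J$ that contain a point $y\in Y$ with
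$\abs{J}D_{n_2}(\ell'(y))\leq K^{-20}$. They are disjoint, they cover $Y$, and
$\abs{J}\leq K^{-19}$. By Lemma~\ref{lem:arc} and maximality, the arc
$f^{n_2}\ell(J)$ has length in $[K^{-20}/4,2K^{-20}]$, curvature at most $K^5$
and distortion $1+O(1/K)$. Apply to it Lemma~\ref{lem:thick} with the constant
$K^5$, and then the induction assumption to the $k-1$ functions
$g,\phi_3,\dotsc,\phi_k$. We get
\begin{equation*}
  \frac{1}{\abs{J}}\int_{J\cap Y}\prod_{i\geq3}\phi_i(f^{n_i}\ell(y)) \dd y
  \leq\prod_{i\geq 3}\int\phi_i \dd m+CK^{750}2^{-cn}+\frac CK.
\end{equation*}
The function $\phi_1\cdot\phi_2\circ f^{n_2}$ varies by $O(1/K)$ on $\ell(J)$.
Multiplying by it, summing over $J$ and averaging over $\ell$, we obtain
\begin{equation*}
  \int\prod_{i=1}^k\phi_i\circ f^{n_i} \dd m\leq
  \int\phi_1\cdot\phi_2\circ f^{n_2} \dd m\cdot\prod_{i\geq 3}\int\phi_i \dd m
  +\frac CK+\hat m(SM\setminus V).
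\end{equation*}
Mixing of order $2$ concludes the proof. \qed

\section{Growth of curves}
\label{sec:growth}

A \emph{level} is an integer $s\geq 0$. For $v\in SM$, its \emph{first passage
time} is $t_s=t_s(v)=\inf\{t\geq 0 \st D_t\geq 2^s\}$. When it is finite, the
vector $w_s(v)=2^{-s}Df^{t_s}v$ has norm in $[1,2^\Lambda]$. Each time is the
first passage time of at most $\Lambda$ levels. In this section, we show that
the orbit behaves typically at most first passage times, outside of
exponentially small sets.

\subsection{Subdividing a segment}

Given a segment $\ell$, write $\ell_t=f^t\circ\ell$ and
$D_t(y)=\abs{\ell_t'(y)}$. The infinite smoothness of $f$ is needed for the
following lemma.

\begin{lem}
\label{lem:yomdin} For any $\epsilon>0$, there exist $r\geq 3$ and $C_1\geq 1$
with the following property. For every segment, there are finer and finer
finite partitions $(\boP_t)_{t\geq0}$ of $[0,1)$ into dyadic intervals such
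that, if $J_t(y)$ is the element of $\boP_t$ containing $y$:
\begin{enumerate}
\item For $J=J_t(y)$, one has $\abs{J}D_t(y)\leq C_1$, and
    $\abs{J}^{i-1}\sup_J\abs{\ell_t^{(i)}}\leq C_1\inf_JD_t$ for $1\leq i\leq
    r+1$. Moreover, $\abs{J_0(y)}\geq 1/C_1$.
\item For $j\leq t$, one has $\abs{J_t(y)}\leq
    C_12^{-4\Lambda(t-j)/r}\abs{J_j(y)}$.
\item Given $n$, call a level $s$ regular for $y$ if $\abs{J_t(y)}\geq
    2^{-s}/C_1$ for every $t\leq n$ such that $\max_{j\leq t}D_j(y)\leq 2^s$.
    For $y$ outside of a set of measure $2^{-\epsilon n/4}$, at most
    $\epsilon n$ levels are not regular.
\end{enumerate}
\end{lem}
\begin{proof}
Take $r\geq 16\Lambda/\epsilon$, then a large multiple $p$ of $r$, and then a
small $\delta>0$. Say that a curve $\gamma$ is bounded on $J$ if
$\abs{J}^{i-1}\sup_J\abs{\gamma^{(i)}}\leq\inf_J\abs{\gamma'}$ for $2\leq
i\leq r+1$. This passes to subintervals, and implies that the distortion is at
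most $2$. We construct $\boP_{kp}$ so that $\ell_{kp}$ is bounded, with length
at most $\delta$, on each element. For $\boP_0$, we take intervals of a fixed
small length.

Let $J\in\boP_{kp}$. Let $\sigma$ be the restriction of $\ell_{kp}$ to $J$,
affinely reparametrized by $[0,1]$, and let
$u=(f^p\sigma)'/\inf\abs{\sigma'}$. Then $\abs{u}\geq 2^{-\Lambda p}$, and the
chain rule gives $\abs{u^{(r)}}\leq 2^{\Lambda p}+C(r,p)\delta\leq 2^{\Lambda
p+1}$. Cut $[0,1]$ into $2^q$ equal parts, where $q=4\Lambda p/r$. On each
part, identified again with $[0,1]$, we get
$\abs{u^{(r)}}\leq\inf\abs{u}/10$. Hence there is a vector valued polynomial
$P$ of degree less than $r$ such that $u-P$ and its first $r$ derivatives are
bounded by $\inf\abs{u}/10$.

Cut this part into the maximal dyadic intervals $I$ whose distance to the
complex roots of $\abs{P}^2$ is at least $\abs{I}$. They are finite in number,
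and there are $O(r)$ of each length. On $I$, the function $\abs{P}^2$ varies
by a factor at most $4^r$. Markov's inequality for polynomials gives
$\abs{I}^i\sup_I\abs{u^{(i)}}\leq 2^{c_r}\inf_I\abs{u}$ for $1\leq i\leq r$,
where the integer $c_r$ only depends on $r$. Cutting $I$ into $2^{c_r}$ equal
parts, we obtain intervals on which $f^p\sigma$ is bounded. The one containing
$y$ has relative length $2^{-\xi_k(y)}$ in $J$, and the above count shows that
the average of $2^{\xi_k/2}$ on $J$ is at most $C(r)2^{q/2}$.

Finally, cut each of these intervals into $2^i$ equal parts, with $i$ minimal
such that their images have length at most $\delta$. This defines
$\boP_{(k+1)p}$. With $a_k=-\log_2\abs{J_{kp}(y)}$, we have
\begin{equation}
\label{eq:ak}
  a_k+q\leq a_{k+1}\leq\max(a_k+\xi_k,\ \log_2D_{(k+1)p}(y)+C).
\end{equation}
Setting $\boP_t=\boP_{kp}$ for $kp\leq t<(k+1)p$, we get (1) and (2).

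If $p$ is large, $C(r)2^{q/2}\leq 2^{\epsilon p/4}$. By successive
conditioning and Chebyshev's inequality, $\sum_{k<\lfloor
n/p\rfloor}\xi_k\leq\epsilon n$ outside of a set of measure $2^{-\epsilon
n/4}$. For such a $y$, let $M_k=\lceil\log_2\max_{j\leq kp}D_j(y)\rceil$ and
$\Xi=\sum_{k<\lfloor n/p\rfloor}\xi_k\delta_{M_k}$. By~\eqref{eq:ak},
\begin{equation*}
  a_k\leq C+\max_{i\leq k}(M_i+\xi_i+\dotsb+\xi_{k-1}).
\end{equation*}
Thus, $s$ is regular as soon as $\Xi([s',s])\leq s-s'$ for all integers
$s'\leq s$. Any other level is the right endpoint of an interval of integers
whose cardinality is at most its $\Xi$-mass. Choosing such intervals greedily
from the right, we cover these levels by disjoint intervals. Hence there are
at most $\Xi(\Z)\leq\epsilon n$ of them.
\end{proof}

\subsection{Rare events at first passage times}

\begin{prop}
\label{prop:rare} Let $(E_L)_{L\geq 1}$ be closed subsets of $M$. Assume that,
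for some $C_0\geq 1$, the $2^{-C_0L}$-neighborhood of $E_L$ has area at most
$C_02^{-L/C_0}$. Let $\epsilon>0$. If $L_0$ is large enough, then for $v\in
SM$ outside of an exponentially small set, at most $\epsilon n$ levels $s$
satisfy $t_s\leq n$ and $f^{t_s}\pi v\in\bigcup_{L\geq L_0}E_L$.
\end{prop}
\begin{proof}
It suffices to get the bound $5\Lambda\epsilon n$. We work on a segment, with
the partitions of Lemma~\ref{lem:yomdin}. The constants $C$ below may depend
on $\epsilon$, but not on $L_0$. Call $t$ \emph{geometric} for $y$ if
$\abs{J_t(y)}D_t(y)\geq 2^{-\Lambda}/C_1$. The time $0$ is geometric, and so
is $t_s\leq n$ if $s+\Lambda$ is regular. We may therefore only count the
geometric times $t\in[\epsilon n,n]$ such that $\ell_t(y)\in E_L$ for some
$L\geq L_0$. Note that, if $i\leq j\leq t$ and $t$ is geometric,
\begin{equation}
\label{eq:descent}
  D_i\leq C_1/\abs{J_i}\leq C_1/\abs{J_t}\leq CD_t\leq C2^{\Lambda(t-j)}D_j.
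\end{equation}

\medskip

\emph{Step 1: choosing a time window.} Let $\delta=\eta/(1000\Lambda)$. For
$T$ a power of $2$, say that $(t,T)$ is blocked if there are consecutive
geometric times $j<j'$ with $j'-j>\delta T$ and $t-T<j'\leq t$. Each pair
$(j,j')$ blocks at most $2(j'-j)/\delta$ pairs $(t,T)$. Fix an integer $k\geq
2/(\delta\epsilon)$. Then at most $\epsilon n$ times $t\leq n$ are blocked for
$k$ values of $T$ or more. We discard them.

Let $C_2=(C_0+1)/(2\Lambda\delta)$. As $m$ is invariant, we may assume, after
removing an exponentially small subset of $SM$, that the orbit up to time $n$
avoids all the $E_L$ with $L>\epsilon n/(2^kC_2)$. For each remaining $t$,
with $\ell_t(y)\in E_L$, there is then a power of two $T\in[C_2L,2^kC_2L)$
such that $T\leq t$ and $(t,T)$ is not blocked. Let $t'$ be the first
geometric time in $(t-T,t]$. If $L_0$ is large, $t-t'\geq T/2$.
By~\eqref{eq:descent},
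\begin{equation}
\label{eq:event}
  \text{$t'$ is geometric},\qquad D_i\leq C2^{\Lambda\delta T}D_j
  \text{ for } t'\leq i\leq j\leq t,\qquad \ell_t(y)\in E_L.
\end{equation}
We call $(t',t,T,L)$ a label, and $[t',t+rT]$ its window. The window contains
at most $CL$ integers.

\medskip

\emph{Step 2: the probability of a label.} Fix a label, and let $\boE$ be the
union of the elements of $\boP_{t+rT}$ that contain a point
satisfying~\eqref{eq:event}. Let $K=2^{2\Lambda\delta T}\geq 2^{(C_0+1)L}$. By
Lemma~\ref{lem:yomdin} (1) and (2), if $L_0$ is large and $y\in\boE$, then
$\ell'_{t'}(y)$ is $(K,t-t')$-monotone and $\ell_t(y)$ is within $1/K$ of
$E_L$. If $J\in\boP_{t'}$ meets $\boE$, the arc $\ell_{t'}(J)$ has length at
least $1/C$, and curvature and distortion at most $C$. Cut it into arcs with
length in $[K^{-3},K^{-2}]$. Apply Lemma~\ref{lem:thick} to each of them, with
only one nonconstant function, at time $t-t'$. We take it $K$-Lipschitz, equal
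to $1$ within $1/K$ of $E_L$ and to $0$ beyond $2/K$. Exponential mixing gives
\begin{equation}
\label{eq:label}
  \abs{\boE\cap J}/\abs{J}\leq C\bigl(2^{-L/C_0}+K^{151}2^{-\eta T/2}+1/K\bigr)
  \leq C2^{-L/C_0}.
\end{equation}

\medskip

\emph{Step 3: summing over labels.} Assume that at least $\epsilon n$ times
receive a label. By Vitali's covering lemma, there are labels among them with
disjoint windows and $\sum L\geq\epsilon n/C$. For a fixed family of labels
with disjoint windows, the conditional bounds~\eqref{eq:label} multiply. There
are at most $CL$ labels with given $t$ and $L$. Hence, the set of such $y$ has
measure at most
\begin{equation*}
  2^{-\epsilon n/(2CC_0)}\Bigl(1+\sum_{L\geq L_0}CL\,2^{-L/(2C_0)}\Bigr)^n.
\end{equation*}
This is exponentially small if $L_0$ is large, uniformly in the segment.
\end{proof}

\subsection{Blow-ups}

A family of Borel sets $V_n\subseteq SM$, indexed by an infinite set of
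integers, is \emph{large} if $\log\hat m(V_n)=o(n)$. A sequence which is not
exponentially small has a large subsequence. A large family stays large if one
removes exponentially small sets, or if one splits $V_n$ into polynomially
many pieces and keeps the biggest one. We pass to subsequences freely.

A pair $(s,t)$ is an \emph{$A$-record} for $v$ if $\max_{0\leq j\leq t}D_j\leq
A2^s$ and $D_t\geq 2^s/A$. For instance, $(s,t_s)$ is a $2^\Lambda$-record.

\begin{lem}
\label{lem:blowup} Let $(V_n)$ be large, and let $c>0$ and $A\geq 1$. Assume
that each $v\in V_n$ has at least $cn$ marked levels $s$, each with a time
$t(v,s)\leq n$ such that $(s,t(v,s))$ is an $A$-record. Then, along a
subsequence, there are integers $s_n,t_n\to\infty$, geodesics $\sigma_n$ with
speed $2^{-s_n}$ defined on a fixed compact interval $I$, and sets
$Z_n\subseteq I$ converging in the Hausdorff sense to a compact set $Z$ with
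$\abs{Z}>0$, such that:
\begin{enumerate}
\item For $z\in Z_n$, the vector $2^{s_n}\sigma_n'(z)$ is in $V_n$, and $s_n$
    is marked for it, with time $t_n$.
\item The curves $\gamma_n=f^{t_n}\sigma_n$ converge in $C^2$ to an immersed
    curve $\gamma$.
\item Assume that $w=\gamma'(z_0)$ is in $E^u(x)$ for some $z_0\in I$ and
    $x\in X$. Then $\gamma=\gamma_w(\cdot-z_0)$, and there are polynomials
    $P_n$ of bounded degree such that
    $\sum_{0\leq j<t_n}\beta_j(\sigma_n')-P_n$ converges uniformly on $I$ to
    $\Upsilon_w(\cdot-z_0)$.
\end{enumerate}
If the marked levels also come with $A$-records for $f^{-1}$, the conclusions
hold for $f$ and $f^{-1}$ simultaneously, with the same $\sigma_n$ and $Z_n$.
\end{lem}
\begin{proof}
Choose segments $\ell$, depending on $n$, such that $Y_n=\{y \st \ell'(y)\in
V_n\}$ has measure at least $\hat m(V_n)$. Apply Lemma~\ref{lem:yomdin} with
$\epsilon=c/10$, to $f$ and if needed to $f^{-1}$, and remove the exceptional
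sets from $Y_n$. Unmark the levels $s\leq cn/10$, and those for which
$s+\lceil\log_2A\rceil$ is not regular. At least $cn/2$ marks remain. For some
constant $i_0$, if $s$ is marked for $y$ with time $t$, then $J_t(y)$ contains
the dyadic interval of length $2^{-s-i_0}$ around $y$.

For a dyadic interval $Q$ of length $2^{-s-i_0}$, let $Y(Q)$ be the set of
$y\in Y_n\cap Q$ for which $s$ is marked. Fix $\kappa\in(0,1)$ and an integer
$T$. Suppose that, for every $Q$, the set $Y(Q)$ meets at most $\kappa2^T$ of
the $2^T$ equal subintervals of $Q$. All marked levels are at most $2\Lambda
n$, and each $y\in Y_n$ has at least $cn/(2T)$ of them in one residue class
modulo $T$. Summing over the possible sets of such levels, we get
\begin{equation*}
  \abs{Y_n}\leq T2^{2\Lambda n/T+1}\kappa^{cn/(2T)}.
\end{equation*}
Fix $\kappa$ with $2^{2\Lambda}\kappa^{c/2}<1$. For each $T$, this inequality
fails for large $n$. Letting $T$ tend slowly to infinity, we find intervals
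$Q_n$, of length $2^{-s_n-i_0}$, such that the sets $Y(Q_n)$ rescaled to
$I=[0,2^{-i_0}]$ have a Hausdorff limit of measure at least $\kappa$. Let
$\sigma_n$ be the restriction of $\ell$ to $Q_n$, reparametrized by $I$.

If $y,y'\in Y(Q_n)$ have times $t\leq t'$, then $J_t(y')=J_t(y)$ has length at
most $C2^{-s_n}$, while $\abs{J_{t'}(y')}\geq 2^{-s_n-i_0}$. By
Lemma~\ref{lem:yomdin}~(2), $t'-t$ is bounded. Hence, we can choose one value
$t_n$ of the time so that the corresponding subsets $Z_n$ still have a limit
of positive measure. This proves (1). By Lemma~\ref{lem:yomdin}~(1), the
curves $\gamma_n$ are bounded in $C^{r+1}$ and their speeds are bounded below.
A subsequence converges in $C^r$, which proves (2).

Let $j<t_n$, and let $J_j$ be the element of $\boP_j$ containing $Q_n$. By
Lemma~\ref{lem:yomdin}~(2), $2^{-s_n}/\abs{J_j}\leq C2^{-4\Lambda(t_n-j)/r}$.
With Lemma~\ref{lem:yomdin}~(1), this shows that the distortion of
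$f^{-i}\gamma$ tends to $1$ as $i\to\infty$. As $\beta_0$ is smooth and
homogeneous, it also gives
\begin{equation}
\label{eq:rth}
  \abs{\partial_z^r\beta_j(\sigma_n'(z))}
  \leq C\Bigl(\frac{2^{s_n}}{\inf_{J_j}D_j}\Bigr)^2\Bigl(\frac{2^{-s_n}}{\abs{J_j}}\Bigr)^r
  \leq C2^{2\Lambda(t_n-j)}2^{-4\Lambda(t_n-j)}.
\end{equation}
Under the assumption of (3), the length of $f^{-i}\gamma$ is
$O(\abs{Df^{-i}w})$. Thus $f^{-i}\gamma$ lies in the local unstable manifold
of $f^{-i}x$ for large $i$, and $\gamma=\gamma_w\circ h$ for a $C^1$ map $h$.
The distortions of $f^{-i}\gamma$ and $f^{-i}\gamma_w$ both tend to $1$, so
$h'$ is constant, and $h(z)=z-z_0$. Finally, subtract from each
$\beta_j(\sigma_n')=\beta_{j-t_n}(\gamma_n')$ its Taylor polynomial of degree
$r-1$ at $z_0$. By~\eqref{eq:rth} and dominated convergence, the sum of the
remainders converges uniformly to the same sum for the $\beta_{-i}(\gamma')$,
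$i\geq1$. This limit differs from $\Upsilon_w(\cdot-z_0)$ by a polynomial of
degree less than $r$.
\end{proof}

Let $(V_n)$ be large, and let $S_n(v)$ be a set of levels with $t_s\leq n$,
depending measurably on $v\in V_n$. A \emph{limit distribution} is a weak limit
$\Pi$ of the measures
\begin{equation*}
  \frac{1}{n\,\hat m(V_n)}\int_{V_n}\sum_{s\in S_n(v)}\delta_{w_s(v)} \dd\hat m(v).
\end{equation*}
Let $\boK$ be a compact set with $\Pi(\boK)>0$. Since $\Card S_n(v)=O(n)$,
there are $c>0$ and $\epsilon_n\to0$ such that a proportion at least $c$ of
$V_n$ has $cn$ levels $s\in S_n(v)$ with $d(w_s(v),\boK)\leq\epsilon_n$.
Marking these levels in Lemma~\ref{lem:blowup}, we get
$\gamma'(Z)\subseteq\boK$. We call this a \emph{blow-up in $\boK$}. The same
definitions apply to the pairs $(w_s^-(v),w_s^+(v))$, where the signs refer to
$f^{-1}$ and $f$.

A level $s$ is \emph{$(A,b)$-good} for $v$ if $t_s\leq b$ and
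$\abs{Df^jw_s(v)}\geq 2^{j/A}/A$ for $0\leq j\leq b-t_s$.

\begin{lem}
\label{lem:typical} Assume that the levels in $S_n(v)$ are $(A,b_n)$-good,
with $b_n\leq n$. Then $\pi_*\Pi\leq\Lambda m$, and $\Pi$-almost every vector
belongs to $E^u$.
\end{lem}
\begin{proof}
Let $\mu$ be a limit of the averages over $V_n$ of
$\frac1n\sum_{j<n}\delta_{f^j\pi v}$. It is invariant, and
$\pi_*\Pi\leq\Lambda\mu$. For fixed $j$, only $O(j)$ levels have $t_s$ within
$j$ of $0$ or $b_n$. Hence, $\Pi$-almost every $w$ satisfies
$\abs{Df^{-j}w}\leq\abs{w}$ and $\abs{Df^jw}\geq 2^{j/A}/A$ for all $j\geq 0$.
By Oseledets theorem for $\mu$, the exponents at $\pi w$ are nonzero and $w\in
E^u$.

Let $G$ be the set of points whose forward orbit equidistributes for $m$. It
has full area, it is a union of stable manifolds, and $\mu_{|G}=\mu(G)m$. It
remains to see that $\pi_*\Pi$ is carried by $G$. Otherwise, there is a
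compact set $\boK\subseteq E^u$ with $\Pi(\boK)>0$ such that $\pi\boK$ lies in
a Pesin block and is disjoint from $G$. Take a blow-up in $\boK$. By (P1), the
stable manifolds through $\gamma(Z)$ cover a set of positive area, disjoint
from $G$. This is a contradiction.
\end{proof}

\section{Turning points are exponentially rare}
\label{sec:turning}

Let $\theta_*$ be the infimum of the $\theta>0$ such that $H(n,\theta n)$ is
exponentially small. It is finite, since this set is empty for
$\theta>\Lambda/2$. Theorem~\ref{thm:turning} says that $\theta_*=0$.

\subsection{Excursions}

Fix $v\in SM$, a time $b\geq 1$ and a number $\chi\in(0,1)$. Write
$B_j=\log_2D_j$. Say that $\tau\in[0,b]$ is a \emph{Pliss time} if
$B_j-B_\tau\geq\chi(j-\tau)$ for all $j\in[\tau,b]$. In particular, $b$ is a
Pliss time. The Pliss times and $0$ cut $(0,b]$ into intervals
$(\tau,\tau']$, called \emph{excursions}. Let $L=\tau'-\tau$ be the duration
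of such an excursion. The time $\tau'$ minimizes $B_j-\chi j$ over
$(\tau,b]$. Comparing with $j=\tau+1$, we get
\begin{equation}
\label{eq:end}
  B_{\tau'}\leq B_\tau+\Lambda+\chi L.
\end{equation}
The excursion is \emph{$\theta$-tall} if $B_j\geq
B_\tau+\Lambda+(\chi+\theta)L$ for some $j\in(\tau,\tau']$. Given $L_0$, it is
\emph{long} if $L\geq L_0$, and \emph{short} otherwise. A level $s$ is
\emph{reached} in the excursion containing $t_s$. If this excursion is short,
then
\begin{equation}
\label{eq:short}
  B_j-B_{t_s}\geq\chi(j-t_s)-(\Lambda+1)L_0\quad\text{for } t_s\leq j\leq b,
\end{equation}
so that $s$ is $(A,b)$-good for some $A=A(\chi,L_0)$. In an excursion which is
not $\theta$-tall, at most $\Lambda+1+(\chi+\theta)L$ levels are reached. The
other excursions are controlled as follows.

\begin{lem}
\label{lem:tall} Let $\theta>\theta_*$ and $\epsilon>0$. If $L_0$ is large
enough, then for $v$ outside of an exponentially small set, for all $b\leq n$
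and all $\chi$, at most $\epsilon n$ levels are reached in long $\theta$-tall
excursions.
\end{lem}
\begin{proof}
By~\eqref{eq:end}, at the top of a $\theta$-tall excursion of duration $L$,
the orbit is in $H(L,\theta L)$. During the whole excursion, it is therefore
in $E_L=\bigcup_{\abs{j}\leq L}f^jH(L,\theta L)$. Let
$\theta'\in(\theta_*,\theta)$. The $C^2$ norm of $f^j$ grows at most
exponentially. Hence, for large $C_0$ and $L$, the $2^{-C_0L}$-neighborhood of
$E_L$ is contained in $\bigcup_{\abs{j}\leq L}f^jH(L,\theta'L)$, which is
exponentially small in $L$. Proposition~\ref{prop:rare} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:turning}}

Assume by contradiction that $\theta_*>0$. Choose
$0<\theta_0<\theta_*<\theta$, so close to each other that
\begin{equation*}
  c_0=\theta_0-\theta(1-2\theta_0/\Lambda)>0.
\end{equation*}

\medskip

\emph{Step 1: there are a large family $(V_n)$, a constant $A$, and times
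$a=a_n$ and $b=b_n$ with $a+b\leq n$, with the following properties. Every
$v\in V_n$ satisfies}
\begin{equation}
\label{eq:cancel}
  \min(D_{-a},D_b)\geq 2^{\theta_0n-1},\qquad
  \abs[\Big]{\sum_{j=-a}^{b-1}\beta_j(v)}\leq 8\cdot 2^{-2\theta_0n}.
\end{equation}
\emph{Moreover, the set $S_n(v)$ of levels in $[c_0n/8,(\theta_0-c_0/8)n]$
that are $(A,b)$-good for $f$ and $(A,a)$-good for $f^{-1}$ has at least
$c_0n/4$ elements.}
\begin{proof}
The sets $H(n,\theta_0n)$ are not exponentially small. For $x$ in this set,
let $u$, $a$ and $b$ be as in the definition. For two thirds of the unit
vectors $v$ at $x$, one has $u=c(v^*+\alpha v)$ with $\abs{c}\geq 1/2$. The
two components of $Df^bu$ in~\eqref{eq:triangular} give $D_b\geq
2^{\theta_0n-1}$ and $\abs{\alpha+\sum_{0\leq j<b}\beta_j}\leq
4\cdot2^{-2\theta_0n}$. In the same way, $D_{-a}\geq 2^{\theta_0n-1}$ and
$\abs{\alpha-\sum_{-a\leq j<0}\beta_j}\leq 4\cdot2^{-2\theta_0n}$. Keeping the
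most frequent value of $(a,b)$, we obtain a large family
satisfying~\eqref{eq:cancel}.

Consider the excursions of $v$ for $f$ up to time $b$, and for $f^{-1}$ up to
time $a$. Summing~\eqref{eq:end}, we see that there are at least
$(2\theta_0n-2-\chi n)/\Lambda$ of them, of which at most $n/L_0$ are long.
Each short excursion lasts at least one unit of time. Hence, the total
duration of the long ones is at most
\begin{equation*}
  n'=(1-2\theta_0/\Lambda+\chi+1/L_0)n+2.
\end{equation*}
Remove from $V_n$ the exceptional sets of Lemma~\ref{lem:tall} for $f$ and
$f^{-1}$. The number of levels reached in a long excursion, in either time
direction, is then at most
\begin{equation*}
  2\epsilon n+(\Lambda+1)n/L_0+(\theta+\chi)n'\leq(\theta_0-3c_0/4)n,
\end{equation*}
if $\epsilon$, $\chi$ and $1/L_0$ are small and $n$ is large. All the levels
in $[c_0n/8,(\theta_0-c_0/8)n]$ are reached in both directions. At least
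$c_0n/4$ of them are thus reached in short excursions in both directions, and
we conclude by~\eqref{eq:short}.
\end{proof}

Let $\Pi$ be a limit distribution of the pairs $(w_s^-(v),w_s^+(v))$, for
$s\in S_n(v)$. It is nonzero. By Lemma~\ref{lem:typical}, both base points
have absolutely continuous distributions, and almost every pair is
\emph{typical}, in the sense that $w^-\in E^s$, $w^+\in E^u$ and $\pi w^\pm\in
X$.

\medskip

\emph{Step 2: consider a blow-up in a compact set $\boK$ of typical pairs,
with times $t_n^\pm$ and curves $\gamma_n^\pm\to\gamma^\pm$. Then the
functions}
\begin{equation*}
  \Sigma_n(z)=\sum_{-t_n^-\leq j<t_n^+}\beta_j(\sigma_n'(z))
\end{equation*}
\emph{are uniformly bounded on $I$. Moreover, for $\Pi$-almost every pair, one
of the functions $\Theta_{w^+}\pm\Theta_{w^-}$ is partly polynomial.}
\begin{proof}
Translate $I$ so that $0\in Z$, and let $(w^-,w^+)\in\boK$ be the derivatives
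of $\gamma^-$ and $\gamma^+$ at $0$. By Lemma~\ref{lem:blowup}~(3),
$\gamma^\pm=\gamma_{w^\pm}$, and
$\Sigma_n-P_n\to\Upsilon_{w^+}-\Upsilon_{w^-}$ uniformly, for some polynomials
$P_n$ of bounded degree. Let $z_n\in Z_n$ tend to $z\in Z$.
By~\eqref{eq:cancel} and homogeneity,
\begin{equation*}
  \Sigma_n(z_n)+\sum_{0\leq j<b-t_n^+}\beta_j((\gamma_n^+)'(z_n))
  -\sum_{0\leq j<a-t_n^-}\beta_j^-((\gamma_n^-)'(z_n))
  =O(2^{2s_n-2\theta_0n})\to0.
\end{equation*}
The numbers $b-t_n^+$ and $a-t_n^-$ tend to infinity, by~\eqref{eq:cancel} and
the bound $s_n\leq(\theta_0-c_0/8)n$. The terms of the two sums are
$O(2^{-2j/A})$ since $s_n$ is good. We can therefore pass to the limit, and we
get $P_n(z_n)\to\Theta_{w^-}(z)-\Theta_{w^+}(z)$. As $Z$ is infinite, $P_n$
converges to a polynomial $P$, by interpolation. Thus, $\Sigma_n$ is uniformly
bounded, and $\Theta_{w^-}-\Theta_{w^+}=P$ on $Z$.

Every compact set of typical pairs with positive measure contains in this way
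a pair satisfying the last assertion. By inner regularity, this assertion
holds almost everywhere.
\end{proof}

\emph{Step 3: the alternative \textup{(S)} of Lemma~\ref{lem:dichotomy} does
not hold.}
\begin{proof}
Assume that it does. By (P2), we can choose $\boK$ in Step~2 so that almost
every point of $\gamma^+$ and of $\gamma^-$ is in $X_1$. Perturbing each
geodesic $\sigma_n$ slightly, we can also assume that almost every point of
$\gamma_n^-$ is in $X_1$, while keeping the convergence of $\gamma_n^\pm$ and
the bound on $\Sigma_n$.

Choose a compact set $Z^+$ in the interior of $I$, with
$\abs{Z^+}>0.9\abs{I}$, such that $\gamma^+(Z^+)$ is in a Pesin block. Let
$I_n^+\subseteq I$ parametrize its image on $\gamma_n^+$ under the stable
holonomy. By (P1), $\abs{I_n^+}>0.8\abs{I}$ for large $n$. For almost every
$z\in I_n^+$, the direction $E^s(\gamma_n^+(z))$ is tangent to a local stable
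manifold of the block, and is uniformly transverse to $\gamma_n^+$. It is
spanned by $v^*+\alpha v$, with $v=(\gamma_n^+)'(z)$ and $\alpha$ bounded.
By~\eqref{eq:triangular}, $E^s(\gamma_n^-(z))$ is spanned by
$v^*+(\alpha-\Sigma_n(z))v$, where now $v=(\gamma_n^-)'(z)$. Hence, it makes
with $\gamma_n^-$ an angle at least $\alpha_0$, for some $\alpha_0>0$
independent of $n$ and $z$.

By (S), we can now choose $\rho>0$ and a compact set $Z^-$ in the interior of
$I$, with $\abs{Z^-}>0.9\abs{I}$, with the following properties. The set
$\gamma^-(Z^-)$ is contained in $X_1$ and in a Pesin block. If $x$ is in this
set and $x'\in X_1\cap W^u(x)$ is within $\rho$ of $x$ along the leaf, then
$E^s(x')$ is within $\alpha_0/2$ of $E^s(x)$, which is the tangent line to
$\gamma^-$. Let $I_n^-$ parametrize the image of $\gamma^-(Z^-)$ on
$\gamma_n^-$ under the unstable holonomy. For large $n$, one has
$\abs{I_n^-}>0.8\abs{I}$, and for almost every $z\in I_n^-$ the angle between
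$E^s(\gamma_n^-(z))$ and $\gamma_n^-$ is at most $\alpha_0/2+o(1)$. Since
$\abs{I_n^+\cap I_n^-}>0$, this is a contradiction.
\end{proof}

In the remaining case, we use exponential mixing to move the future while the
past is kept fixed.

\medskip

\emph{Step 4: any compact set $\boK$ of typical pairs with $\Pi(\boK)>0$
contains a pair $(w^-,w^+)$ such that $\{y\in\R \st
(w^-,\gamma_{w^+}'(y))\in\boK\}$ has positive measure.}
\begin{proof}
Let $C_3$ be such that the $C^2$ norm of $f^{\pm j}$ is at most $2^{C_3j}$ for
$j\geq1$. Let $\rho=2^{-2C_3\zeta n}$, where $\zeta>0$ is so small that
$\rho^6\geq 2^{-\eta c_0n/(4\Lambda)}$.

On a large subfamily of $(V_n)$, each vector has $cn$ levels $s\in S_n(v)$
whose pair is $o(1)$-close to $\boK$. The times $t_s^\pm$ are nondecreasing in
$s$, and their sum is at most $n$. Decreasing $c$, we may assume that each of
them varies by at most $\zeta n$ over these levels, which we call selected.
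Let $s_0$ be the smallest selected level. Splitting into polynomially many
pieces, we may assume that $s_0$ and $t^\pm=t_{s_0}^\pm$ do not depend on $v$,
and that $w^\pm_{s_0}(v)$ is within $1/n$ of a fixed vector $\bar w_n^\pm$.

Cover $M$ by $O(\rho^{-2})$ balls of radius $\rho$, with bounded overlap. As
$t^-+t^+\geq c_0n/(4\Lambda)$, exponential mixing gives
\begin{equation*}
  m(f^{t^-}B\cap f^{-t^+}B')\leq C\rho^4+C2^{-\eta(t^-+t^+)}\rho^{-2}\leq C\rho^4
\end{equation*}
for any two of them. Choose $B$ so that the vectors of our family with
$f^{-t^-}\pi v\in B$ have measure at least $\rho^22^{-o(n)}$, and keep only
these vectors. The points $f^{t^+}\pi v$ then meet at least
$\rho^{-2}2^{-o(n)}$ balls $B'$. The union $U_n$ of these balls has area
$2^{-o(n)}$. Let $\kappa_n=\abs{\bar w_n^+}$; we may assume that
$\kappa_n\to\kappa>0$. Let $V_n'$ be the set of unit vectors $v'$ based in
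$U_n$ such that $\kappa_nv'$ is within $C/n$ of $\bar w_n^+$. This family is
large. To each $v'\in V_n'$ we associate a \emph{companion}, that is, one of
the vectors $v$ we kept such that $f^{t^+}\pi v$ and $\pi v'$ are in a common
ball.

Let $w=w_{s_0}^+(v)$ and $j\leq\min(\zeta n,b-t^+)$. Since $s_0$ is good,
\eqref{eq:triangular} gives $\norm{Df^j(\pi w)}\leq C\abs{Df^jw}$. If $w'$ is
within $C/n$ of $w$ and is based within $2\rho$ of $\pi w$, we deduce that
\begin{equation}
\label{eq:stability}
  \abs{Df^jw'-Df^jw}\leq C\abs{Df^jw}/n+C2^{C_3j}\rho=o(1)\abs{Df^jw},
\end{equation}
and that the base points remain $o(1)$-close. The same holds for $f^{-1}$ and
$w_{s_0}^-(v)$.

For each selected level $s$ of the companion $v$, mark for $v'$ the level
$s-s_0$, with time $t_s^+(v)-t^+$. By~\eqref{eq:stability} with
$w'=\kappa_nv'$, these are records, with a uniform constant. Apply
Lemma~\ref{lem:blowup} to $(V_n')$. For $z\in Z_n$, let $v$ be the
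corresponding companion and let $s=s_0+s_n$. Then
$w_s^+(v)=\kappa_n\gamma_n'(z)+o(1)$.

It remains to fix the past. Let $v$ and $\tilde v$ be the companions of two
points of $Z_n$, with $t=t_s^-(v)\leq\tilde t=t_s^-(\tilde v)$. The vectors
$w_{s_0}^-(v)$ and $w_{s_0}^-(\tilde v)$ are based in $B$,
so~\eqref{eq:stability} applies to them. As $s$ is good for $v$,
\begin{equation*}
  2^s2^{(\tilde t-t)/A}/A\leq D_{-\tilde t}(v)\leq 2D_{-\tilde t}(\tilde v)\leq 2^{s+\Lambda+1}.
\end{equation*}
Thus, $t_s^-$ takes a bounded number of values on $Z_n$. Shrinking $Z_n$, we
may assume that it is constant, and that the limit $Z$ still has positive
measure. By~\eqref{eq:stability}, all the $w_s^-(v)$ are then within $o(1)$ of
each other, and we may assume that they converge to a vector $w^-$. It follows
that $(w^-,\kappa\gamma'(z))\in\boK$ for all $z\in Z$. Let $z_0\in Z$ and
$w^+=\kappa\gamma'(z_0)$. By Lemma~\ref{lem:blowup}~(3),
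$\kappa\gamma'(z)=\gamma_{w^+}'((z-z_0)/\kappa)$, which proves the claim.
\end{proof}

We can now conclude. By Step~3, the alternative (R) holds. By Step~2, there is
a compact set $\boK$ of typical pairs, with $\Pi(\boK)>0$, on which one of
$\Theta_{w^+}\pm\Theta_{w^-}$ is partly polynomial while $\Theta_{w^+}$ is
not. Let $(w^-,w^+)$ be given by Step~4. By~\eqref{eq:covariance}, for one
choice of the sign and for $y$ in a set of positive measure, the function
$z\mapsto\Theta_{w^+}(y+z)\pm\Theta_{w^-}(z)$ is partly polynomial. By
Lemma~\ref{lem:functional} in the appendix, $\Theta_{w^+}$ is partly
polynomial. This contradiction proves Theorem~\ref{thm:turning}. \qed

\section{Large deviations and returns to Pesin sets}
\label{sec:pesin}

\subsection{Proof of Theorem~\ref{thm:LD}}

Let $\hat f$ be the action of $f$ on the projective bundle $\Pbb TM$, and let
$m^u$ be the lift of $m$ to $E^u$. It is ergodic. We will show that, for any
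continuous function $\psi$ on $\Pbb TM$ and any $\epsilon_0>0$, the sets
\begin{equation*}
  V_n=\Bigl\{v\in SM \st \frac1n\sum_{j<n}\psi(\hat f^j[v])\geq\int\psi \dd m^u+\epsilon_0\Bigr\}
\end{equation*}
are exponentially small. The theorem follows by taking $\psi=\pm\phi\circ\pi$
and $\psi([v])=\pm\log(\abs{Dfv}/\abs{v})$, since
$D_n(v)\geq\norm{Df^n(x)}/2$ for two thirds of the unit vectors at $x$.

Assume that $(V_n)$ is large along a subsequence. Let $\hat\mu$ be a limit of
the averages over $V_n$ of $\frac1n\sum_{j<n}\delta_{\hat f^j[v]}$. It is
invariant and different from $m^u$, and it is not affected by the removal of
exponentially small sets. We will get a contradiction by showing that
$\hat\mu\ll m^u$.

Fix $\epsilon>0$. Below, $C$ does not depend on $\epsilon$.
By~\eqref{eq:direction}, we may assume that $B_j\geq-\epsilon n$ for all
$j\leq n$. Consider the excursions up to time $b=n$, with
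$\chi=\theta=\chi_0/4$. Since $\theta_*=0$, we may assume the conclusion of
Lemma~\ref{lem:tall}, for some large $L_0$. On an excursion that starts at a
Pliss time $\tau$, one has $B_j\geq B_\tau$. If it is long, it is therefore
$\theta$-tall, by Lemma~\ref{lem:osc}. If the first excursion is long and not
$\theta$-tall, the same lemma bounds its duration by $C\epsilon n$. In total,
at most $C\epsilon n$ levels are reached in long excursions.

Let $S_n(v)$ be the set of levels reached in short excursions, and call their
first passage times good. Let $t<t'$ be consecutive good times, or let $t$ be
the last good time and $t'=n+1$. The levels in $(B_t,B_{t'-1}]$ are reached in
long excursions. By~\eqref{eq:short}, there are at least $\chi(t'-t)/2$ of
them if $t'-t$ exceeds some constant $L_1=L_1(L_0)$. Hence, these intervals of
length more than $L_1$ have total length at most $C\epsilon n$. Before the
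first good time, one has $-\epsilon n\leq B_j\leq C\epsilon n$, so this time
exists and is at most $C\epsilon n$ by Lemma~\ref{lem:osc}, if $\epsilon$ is
small. Thus, all but $C\epsilon n$ times in $[0,n)$ follow a good time by at
most $L_1$.

Let $\Pi$ be a limit distribution for the sets $S_n(v)$, and $[\Pi]$ its image
in $\Pbb TM$. We have shown that $\hat\mu$ is bounded by $\sum_{j=0}^{L_1}\hat
f^j_*[\Pi]$ plus a measure of mass $C\epsilon$. By Lemma~\ref{lem:typical},
$[\Pi]\ll m^u$. As $\epsilon$ is arbitrary, $\hat\mu\ll m^u$. \qed

\subsection{Proof of Theorem~\ref{thm:pesin}}

Let $\epsilon'=\min(\epsilon,\lambda)/12$, and
\begin{equation*}
  F(x)=\sup_{n\in\Z}\Bigl(\abs[\big]{\log\norm{Df^n(x)}-\lambda\abs{n}}-\epsilon'\abs{n}\Bigr).
\end{equation*}
Note that $\norm{Df^{-n}(x)}=\norm{Df^n(f^{-n}x)}$. If $F(x)>u$, there is a
deviation at some time $n$ with $\abs{n}\geq u/C$. By Theorem~\ref{thm:LD},
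$F$ has exponential tails.

Let $e_n$ be a most contracted direction of $Df^n(x)$. The angle between $e_n$
and $e_{n+1}$ is at most $C\norm{Df^n(x)}^{-2}$. Hence, for $n\geq0$,
\begin{equation}
\label{eq:en}
  \angle(e_n,E^s)+\angle(e_{-n},E^u)\leq Ce^{2F-2(\lambda-\epsilon')n}.
\end{equation}
It follows that $\abs{Df^ne^s}$ and $\abs{Df^{-n}e^u}$ are at most
$Ce^{3F-(\lambda-3\epsilon')n}$. We also have
$\norm{Df^n}^{-1}\leq\abs{Df^ne}\leq\norm{Df^n}$ for any unit vector $e$, and
$\abs{Df^ne^u}\abs{Df^ne^s}\,\omega(f^nx)=\omega(x)$. Let $Q=Ce^{3F}/\omega$.
We deduce that $e^{-\lambda n}\abs{Df^ne^u}$, $e^{\lambda n}\abs{Df^ne^s}$ and
their inverses are at most $Qe^{3\epsilon'\abs{n}}$, for all $n\in\Z$.
Therefore,
\begin{equation}
\label{eq:R}
  R_\epsilon\leq Q^3\leq Ce^{9F}/\omega^3.
\end{equation}

If $F(x)\leq\epsilon'n$ and $\omega(x)\leq e^{-3\lambda n}$, then
$\abs{Df^ne^s}$ and
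$\abs{Df^{-n}e^s}\leq\abs{Df^{-n}e^u}+\omega\norm{Df^{-n}}$ are at most
$Ce^{-\lambda n/2}$. For large $n$, this gives $x\in H(2n,\lambda n/2)$. By
Theorem~\ref{thm:turning}, $-\log\omega$ has exponential tails.
With~\eqref{eq:R}, this proves (1).

For (2), we use the following result of Gou\"ezel and
Stoyanov~\cite[Theorem~4.1]{GS}. Consider a continuous map of a compact space
with an ergodic probability, and a subadditive sequence of continuous
functions $u_n$ with $u_n/n\to0$ almost everywhere. Assume that $u_n$ and the
Birkhoff sums of all continuous functions have exponential large deviations.
Then, for all $\epsilon',\delta'>0$, there is $C'$ such that, outside of an
exponentially small set, $\sup_{k\geq 0}(\abs{u_k}-\epsilon'k)\leq C'$ at all
but $\delta'n$ of the first $n$ iterates. By Theorem~\ref{thm:LD}, this
applies to $f^{\pm1}$ and $u_n=\log\norm{Df^{\pm n}}-n\lambda$. As $m$ is
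invariant, we obtain $C'$ such that, outside of an exponentially small set,
$F(f^jx)>C'$ for fewer than $\delta n/2$ times $j\in[0,n)$.

The angle is handled as in~\cite[Section~6]{GS}. Choose $\omega_0>0$ with
$m\{\omega>3\omega_0\}>1-\delta/4$. For large $N$, the open set $U$ where
$\norm{Df^{\pm N}}>1$ and $\sin\angle(e_N,e_{-N})>2\omega_0$ has area more
than $1-\delta/4$. Moreover, $\omega\geq\omega_0$ on $U\cap\{F\leq C'\}$,
by~\eqref{eq:en}. Apply Theorem~\ref{thm:LD} to a continuous function
$\phi\leq1_U$ with integral more than $1-\delta/3$. Outside of an
exponentially small set, fewer than $\delta n/2$ of the first $n$ iterates are
not in $U$. As $R_\epsilon$ is bounded on $U\cap\{F\leq C'\}$
by~\eqref{eq:R}, this proves (2). \qed

\subsection{Proof of Corollary~\ref{cor:young}}

One implication is Young's theorem~\cite{young}. For the other one, let
$\epsilon$ be small. Choose $c\geq 1$ so that the sets
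$\{cR_\epsilon=e^{\epsilon l}\}$ have zero area for all integers $l$. The sets
$\Lambda_l=\{cR_\epsilon\leq e^{\epsilon l}\}$ are the regular level sets of a
$(\lambda/2,\epsilon)$-hyperbolic set, in the terminology of~\cite{CLP}. As
$m$ is an ergodic hyperbolic SRB measure, \cite[Theorems~B and~C,
Proposition~12.1]{CLP} give the following objects: integers $l$ and $T$, a
disk $O$ bounded by four stable and unstable curves with
$m(O\cap\Lambda_l)>0$, and a rectangle $\Gamma$, containing almost all of
$O\cap\Lambda_l$, such that the first return map of $f^T$ to $\Gamma$ defines a
Young tower for $m$.

We have to estimate the return time. Let $4\delta=m(O\cap\Lambda_l)$ and
$P=\{R_{\epsilon/2}\leq C\}$. By Theorem~\ref{thm:pesin}, if $C$ is large,
then $m(P)>1-\delta$ and, outside of an exponentially small set, fewer than
$\delta n$ of the first $n$ iterates under $f^T$ are not in $P$. On $P$, the
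directions $E^u$ and $E^s$ are continuous, and only finitely many terms matter
in the supremum defining $R_\epsilon$. Thus, $R_\epsilon$ is continuous on
$P$. Hence there is an open set $U$ with $U\cap P=O\cap\Lambda_l\cap P$ up to
a null set, and $m(U)\geq3\delta$. By Theorem~\ref{thm:LD} for $f^T$, outside
of an exponentially small set, at least $2\delta n$ of these iterates are in
$U$. For large $n$, one of the positive iterates is therefore in $\Gamma$.

The set of points of $\Gamma$ with return time more than $n$ has thus
exponentially small area. It is a union of stable fibers of $\Gamma$. The
stable holonomies in $\Gamma$ have bounded Jacobians, and the conditional
measures of $m$ on its unstable curves are uniformly comparable to length.
Hence, this set has exponentially small length on each of these curves. \qed

\appendix

\section{A functional equation}

The argument below is in the spirit of the classical treatment of the Cauchy
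and Pexider equations on restricted domains.

\begin{lem}
\label{lem:functional} Let $F,G:\R\to\R$ be Borel functions. Assume that
$z\mapsto F(y+z)+G(z)$ is partly polynomial for all $y$ in a set of positive
measure. Then $F$ is partly polynomial.
\end{lem}
\begin{proof}
For some $r$, the divided difference of this function at the nodes
$z_0,\dotsc,z_r$ vanishes for a set of $(y,z_0,\dotsc,z_r)$ of positive
measure. Fixing $z_1,\dotsc,z_r$ by Fubini, we obtain polynomials $P_y$ and a
Borel set $E\subseteq\R^2$ of positive measure on which $F(y+z)+G(z)=P_y(z)$.
After translating the two variables and dilating them by a common factor, we
may assume that $[-10,10]^2\setminus E$ has measure at most $1/10$.

Let $\abs{k}\leq 2$. There is $y\in[-1,1]$ such that $(y,z)$ and $(y+k,z)$ are
both in $E$ for all $z\in[-10,10]$ outside of a set of measure $1/10$.
Subtracting the two equations, we find a polynomial $Q_k$ such that
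\begin{equation*}
  F(x+k)-F(x)=Q_k(x)
\end{equation*}
for all $x\in[-9,9]$ outside of a set of measure $1/10$. For
$\abs{k},\abs{k'}\leq 1$, it follows that
\begin{equation*}
  Q_{k+k'}(x)=Q_k(x+k')+Q_{k'}(x)
\end{equation*}
on a set of positive measure, and hence identically. Subtracting a polynomial
from $F$, we may assume that $Q_1=0$. Then $Q_k(x+1)=Q_{k+1}(x)=Q_k(x)$ for
$\abs{k}\leq 1$, so $Q_k$ is a constant $q(k)$. The function $q$ is additive
on $[-1,1]$. It is bounded, because $F$ is bounded on $[-10,10]$ outside of a
set of measure $1$. Hence it is linear, and it vanishes since $q(1)=0$. By
Fubini, there is $x$ such that $F(x+k)=F(x)$ for a set of $k$ of positive
measure.
\end{proof}

\end{document}
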